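\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{{\rm i}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}

\begin{document}

\title{Strong Szeg\H{o} theorem on a hypersurface in $\C^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determinant of the moments of degree at most $n$ of a smooth weight on the boundary of a strongly $\C$-convex domain in $\C^d$, $d\ge2$. In one variable this is the generalized Toeplitz determinant of a Jordan curve. In several variables, without circular symmetry, essentially only its leading order was known. We prove that its logarithm has a complete asymptotic expansion. The role of the Grunsky operator is played by the tensor that measures how far Lempert's exterior mapping function is from being holomorphic. We also prove a strong Szeg\H{o} formula for the dependence on the weight, which gives a central limit theorem, and we find the pointwise asymptotics of the reproducing kernel of the polynomials on and outside the hypersurface.
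\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Definitions and results}
Let $\Omega$ be a bounded domain in $\C^d$, $d\ge 2$, with $C^\infty$ boundary $\Gamma$ and surface measure $dS$. For a real function $g\in C^\infty(\Gamma)$ we consider
\begin{equation}\label{Dn}
D_n[e^g]=\det\left(\int_\Gamma z^{\ma}\bar z^{\mb}e^{g(z)}\,dS\right)_{|\ma|,|\mb|\le n},
\end{equation}
where $\ma$ and $\mb$ are multi-indices. The matrix has size $N=\binom{n+d}{d}$, and Andr\'eief's identity gives
\begin{equation}\label{gas}
D_n[e^g]=\frac1{N!}\int_{\Gamma^N}\big|\det(z_\mu^{\ma})_{\mu,\ma}\big|^2\prod_{\mu=1}^Ne^{g(z_\mu)}\,dS(z_\mu).
\end{equation}
Thus $D_n[1]$ is the partition function of a determinantal gas of $N$ particles on $\Gamma$. For $d=1$ this is the Coulomb gas at $\beta=2$ on a Jordan curve. Johansson \cite{Jo2} proved a strong Szeg\H{o} theorem in that case. In particular, the ratio between the partition functions of the curve and of a circle with the same capacity tends to $\det(I-B^*B)^{-1/2}$, where $B$ is the Grunsky operator of the exterior mapping function. Our purpose is to develop the corresponding theory in several variables.

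Write $\xi\cdot z=\sum\xi_jz_j$, let $r$ be a defining function for $\Omega$, and put $\partial r=(\partial r/\partial z_j)_j$. We assume throughout that $\Omega$ is \emph{strongly $\C$-convex}, that is,
\begin{equation}\label{Cconv}
|\partial r(\zeta)\cdot(\zeta-z)|\ge c|\zeta-z|^2,\qquad \zeta\in\Gamma,\ z\in\overline\Omega,
\end{equation}
for some $c>0$. All strongly convex domains satisfy \eqref{Cconv}, and for $d=1$ it holds for every smooth Jordan domain. The condition implies that $\Gamma$ is strongly pseudoconvex. Since \eqref{Dn} is invariant under translations, we take $0\in\Omega$. The complex tangent hyperplane at $\zeta\in\Gamma$ is then $\{z\,;\,\zeta^*\cdot z=1\}$, where $\zeta^*=\partial r(\zeta)/(\partial r(\zeta)\cdot\zeta)$. We use the same notation for other domains.

Lempert's theory of extremal discs, which is recalled in Section \ref{sec:main}, provides a substitute for the exterior mapping function. There is a smooth, strongly convex domain $\Omega_0$, which is \emph{circled}, i.e.\ invariant under $z\mapsto e^{\I\theta}z$, and a map $\phi:\C^d\setminus\Omega_0\to\C^d\setminus\Omega$ which is holomorphic on each complex line through the origin. With $X=\partial\Omega_0$ we have
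\begin{equation}\label{phiexp}
\phi(wx)=wx+\phi_0(x)+\phi_{-1}(x)w^{-1}+\dots,\qquad x\in X,\ |w|\ge1,
\end{equation}
and $\phi$ is a diffeomorphism from $X$ onto $\Gamma$. Let $\rho$ be the Minkowski functional of $\Omega_0$, so that $\rho(wx)=|w|$, and put
\begin{equation*}
m=d-1,\qquad \alpha=-\I\,x^*\cdot dx,\qquad \nu=(2\pi)^{-d}\,|\alpha\wedge(d\alpha)^m|.
\end{equation*}
Then $\alpha$ is a real contact form on $X$ and $\nu$ is a probability measure, both invariant under $x\mapsto e^{\I\theta}x$. The function $\log\rho\circ\phi^{-1}$ is the pluricomplex Green function of $\overline\Omega$, and $\nu$ corresponds to its equilibrium measure, see \cite{Le3}, \cite{BLM}. These two facts will not be needed in the proofs. We identify $\Gamma$ with $X$ by means of $\phi$, and define $W\in C^\infty(X)$ by
\begin{equation*}
e^g\,dS=W\,d\nu.
\end{equation*}

The map $\phi$ takes the complex tangent spaces of $X$ to those of $\Gamma$, but in general it is not complex linear on them. Call a frame $Z_1,\dots,Z_m$ of tangent vectors of type $(1,0)$ \emph{unitary} if $d\alpha(Z_a,\bar Z_b)=\I\delta_{ab}$. Given a unitary frame for $X$, the tangent vectors of type $(0,1)$ for $\Gamma$ are spanned by
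\begin{equation}\label{Phi}
\bar Z_a+\sum_{b=1}^m\Phi_{ba}Z_b,\qquad 1\le a\le m,
\end{equation}
where $\Phi=\Phi(x)$ is a symmetric matrix of norm $<1$. This is the \emph{deformation tensor}, compare \cite{BD}. Its singular values do not depend on the frame.

The determinant that takes the place of the one for the circle is
\begin{equation*}
D_n^0=\det\left(\int_Xz^{\ma}\bar z^{\mb}\,d\nu\right)_{|\ma|,|\mb|\le n}.
\end{equation*}
The main result of the paper is the following.

\begin{theorem}\label{thm:main}
Let $\Omega$ be strongly $\C$-convex with $C^\infty$ boundary, and let $g\in C^\infty(\Gamma)$ be real. There are constants $\kappa,c_1,c_2,\dots$ such that, for every $J\ge d$,
\begin{equation}\label{mainexp}
\log\frac{D_n[e^g]}{D_n^0}=\frac{n^d}{d!}\int_X\Big(\log W-\frac12\log\det(I-\Phi^*\Phi)\Big)d\nu+\kappa\log n+\sum_{s=1}^Jc_sn^{d-s}+O(n^{d-J-1})
\end{equation}
as $n\to\infty$.
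\end{theorem}

The denominator is covered by the known theory of Bergman kernels, see \cite{Do} and the end of Section \ref{sec:main}. Let $\nu_t$ be the measure $\nu$ for the circled domain with Minkowski functional $\rho^t|z|^{1-t}$, regarded as a measure on projective space. Then
\begin{equation}\label{D0}
\log D_n^0=\sum_{|\ma|\le n}\log\frac{m!\,\ma!}{(m+|\ma|)!}-\frac{2n^{d+1}}{(d+1)\,m!}\int_0^1\!\int\log\frac{\rho(z)}{|z|}\,d\nu_t\,dt+\dots,
\end{equation}
where the dots stand for a complete expansion in $\log n$ and $n^{d},n^{d-1},\dots$. Together, \eqref{mainexp} and \eqref{D0} give the free energy $\log D_n[1]$ to all orders.

If the reference measure is the equilibrium measure, so that $W=1$, the coefficient of $n^d/d!$ in \eqref{mainexp} is
\begin{equation}\label{energy}
\mathcal E(\Gamma)=-\frac12\int_X\log\det(I-\Phi^*\Phi)\,d\nu .
\end{equation}
This has the same form as the term $-\frac12\log\det(I-B^*B)$ for a curve, which is a multiple of the Loewner energy. We have $\mathcal E(\Gamma)\ge0$, with equality exactly when $\phi$ is a translation. Hence the ratio in \eqref{mainexp}, with $W=1$, grows like $e^{cn^d}$ unless $\Omega$ is a translate of a circled domain. For a smooth curve the corresponding ratio stays bounded.

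\subsection{Discussion}
For $d=1$ the subject begins with Szeg\H{o}'s work \cite{Sz} on orthogonal polynomials on a curve. The strong theorem was proved in relative form in \cite{Jo1}, and including the partition function in \cite{Jo2}. It has been extended to all temperatures, to arcs and to external potentials in \cite{CJ}, \cite{CJV} and \cite{JW}. Domains with corners are treated in \cite{JV}.

For $d\ge2$ the order $n^{d+1}$ of $\log D_n$ is given by the transfinite diameter, and it is understood for very general sets and measures, see \cite{Za}, \cite{Ru}, \cite{BB}. The normalized one-point function converges weakly to the equilibrium measure \cite{BBW}, and error bounds with a small power saving are given in \cite{DMN}. As far as I know, finer results have required a special structure. For a circled domain with an invariant measure, homogeneous polynomials of different degrees are orthogonal, and one can use the Bergman kernel expansion of Catlin and Zelditch \cite{Ca}, \cite{Ze}. Okikiolu \cite{Ok} and Guillemin and Okikiolu \cite{GO} proved strong Szeg\H{o} theorems for truncations to spectral subspaces of an operator with periodic flow. Berman \cite{Be} proved central limit theorems for gases that fill an open set. On a general $\Gamma$ no operator is given whose spectral subspaces are the polynomials of degree at most $n$, and these theories do not apply directly.

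The new ingredient here is an explicit family of Faber polynomials in $d$ variables, obtained by expanding the Cauchy--Leray kernel along Lempert's discs. It turns $D_n[e^g]/D_n^0$ into the determinant of a truncation of one fixed operator, as Faber polynomials do in \cite{JV} for $d=1$. We prove that this operator is a Toeplitz operator in the sense of Boutet de Monvel and Guillemin \cite{BG}, and we compute its symbol. The remaining step is a Szeg\H{o} theorem of the kind proved in \cite{GO}, for which we give a short proof by Wiener--Hopf factorization. Our way of recognizing a Toeplitz operator from its kernel is related to criteria in \cite{Ch} and \cite[Ch.~7]{MM}.

We do not have closed formulas for $\kappa$ and the $c_s$, apart from the information in the next subsection. The constant term $c_d$ involves a Fredholm determinant. We make no attempt to find the optimal regularity, and we do not treat domains that are only strongly pseudoconvex, for which the map $\phi$ is not available.

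\subsection{The dependence on the symbol}
The \emph{modes} of a function $f$ on $X$ are
\begin{equation*}
\hat f_j(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{-\I j\theta}f(e^{\I\theta}x)\,d\theta,\qquad j\in\mathbb Z.
\end{equation*}
Let $|\bar\partial_bg|^2=\sum_a|\bar Z_ag|^2$, where now $Z_1,\dots,Z_m$ is a unitary frame for $\Gamma$, and define
\begin{equation}\label{norm}
\|g\|_\Gamma^2=\sum_{j=1}^\infty j\int_X|\hat g_j|^2\,d\nu+\frac1{d-1}\int_X|\bar\partial_bg|^2\,d\nu.
\end{equation}
Write $\E_n$ for expectation with respect to the probability measure on $\Gamma^N$ given by \eqref{gas} with $g=0$, and put $S_n(g)=\sum_\mu g(z_\mu)$.

\begin{theorem}\label{thm:strong}
Under the assumptions of Theorem \ref{thm:main},
\begin{equation}\label{strong}
\log\frac{D_n[e^g]}{D_n[1]}=\E_n[S_n(g)]+\frac{n^{d-1}}{2(d-1)!}\|g\|_\Gamma^2+O(n^{d-2}\log n).
\end{equation}
Moreover, $n^{-(d-1)/2}(S_n(g)-\E_n[S_n(g)])$ converges in distribution to a centered Gaussian variable with variance $\|g\|_\Gamma^2/(d-1)!$.
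\end{theorem}

The first term in \eqref{norm} is the average over Lempert's discs of the $H^{1/2}$-norm in the classical strong Szeg\H{o} theorem. The second term is a local energy along the complex tangent directions. The proof is in Section \ref{sec:strong}.

\subsection{The reproducing kernel}
Let $K_n(z)=\sum_i|p_i(z)|^2$, where the $p_i$ form an orthonormal basis in $L^2(e^g\,dS)$ of the polynomials of degree at most $n$. For a general set one knows that $\frac1{2n}\log K_n$ tends to the Green function, see \cite{BlSh}. We obtain the analogue of Szeg\H{o}'s pointwise formula.

We will see that $\Phi$, written in a frame that is invariant under rotation, extends holomorphically from each circle $\{wx\,;\,|w|=1\}$ to the disc $\{wx\,;\,|w|>1\}\cup\{\infty\}$. Define the Szeg\H{o} function $|\cD|$ by requiring that $\log|\cD|$ is harmonic on each of these discs, and that
\begin{equation}\label{Szfun}
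|\cD|^2=W\det(I-\Phi^*\Phi)^{-1/2}\quad\text{on }X.
\end{equation}

\begin{theorem}\label{thm:kernel}
Under the assumptions of Theorem \ref{thm:main} there are continuous functions $b,b_1,b_2,\dots$ on $\Gamma$ such that, for every $J\ge d$ and uniformly on $\Gamma$,
\begin{equation}\label{Kon}
WK_n=\frac{n^d}{d!}+b\log n+\sum_{s=1}^Jb_sn^{d-s}+O(n^{d-J-1}).
\end{equation}
Furthermore, for $\epsilon>0$ and uniformly in $\rho(y)\ge1+\epsilon$,
\begin{equation}\label{Kout}
K_n(\phi(y))=\frac{n^{d-1}}{(d-1)!}\,\frac{\rho(y)^{2n+2}}{\rho(y)^2-1}\,\frac{\det(I-\Phi(y)^*\Phi(y))^{-1/2}}{|\cD(y)|^2}\,\big(1+O(1/n)\big).
\end{equation}
\end{theorem}

This is proved in Section \ref{sec:kernel}. Formula \eqref{Kon}, with $g=0$, gives a complete expansion of the expectation in \eqref{strong}.

\section{Proof of the main theorem}\label{sec:main}

In this section we prove Theorem \ref{thm:main}, assuming Lemma \ref{lem:key}, whose proof is given in Section \ref{sec:key}.

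We begin with the construction of $\phi$. The dual domain $\Omega^*=\{\xi\,;\,\xi\cdot z\neq1\text{ for all }z\in\overline\Omega\}$ is bounded, smooth and strongly $\C$-convex, and it contains $0$. The map $\zeta\mapsto\zeta^*$ is a diffeomorphism from $\Gamma$ onto $\partial\Omega^*$, and its inverse is the corresponding map for $\Omega^*$, see \cite[Sec.~2.5]{APS}, \cite{Le3}. Let $r^*$ be a defining function for $\Omega^*$. Lempert's theorem \cite{Le1}, \cite{Le2}, \cite{Le4}, applied to $\Omega^*$ with base point $0$, says the following.
\begin{itemize}
\item The Kobayashi indicatrix $\Omega_0^*$ is a smooth, strongly convex, circled domain.
\item For $v\in\partial\Omega_0^*$ there is a unique extremal disc $\lambda_v(t)$, $|t|\le1$, with $\lambda_v(0)=0$ and $\lambda_v'(0)=v$. It maps the open disc into $\Omega^*$ and the unit circle into $\partial\Omega^*$, and $\lambda_{e^{\I\theta}v}(t)=\lambda_v(e^{\I\theta}t)$.
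\item There is a unique holomorphic map $\tilde\lambda_v$ such that $\lambda_v'\cdot\tilde\lambda_v=1$ and $\tilde\lambda_v(t)/t$ is a positive multiple of $\partial r^*(\lambda_v(t))$ for $|t|=1$. The function $\lambda_v\cdot\tilde\lambda_v$ vanishes in the closed disc only at $t=0$.
\item Both maps are $C^\infty$ in $(v,t)$ for $|t|\le1$, and $v\mapsto\lambda_v(1)$ is a diffeomorphism onto $\partial\Omega^*$.
\end{itemize}
Let $\Omega_0$ be the dual of $\Omega_0^*$. For $x\in X$ and $|w|\ge1$ put $v=x^*$, $t=1/w$, and
\begin{equation*}
\xi(wx)=\lambda_v(t),\qquad \phi(wx)=\frac{\tilde\lambda_v(t)}{\lambda_v(t)\cdot\tilde\lambda_v(t)},\qquad h(wx)=\frac{t}{\lambda_v(t)\cdot\tilde\lambda_v(t)}.
\end{equation*}
Then $\xi\cdot\phi=1$, and $h(wx)$ is holomorphic and without zeros in $|w|>1$, including $\infty$. Also, $\phi$ is a diffeomorphism from $X$ onto $\Gamma$, with $\xi(x)=\phi(x)^*$.

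The one-form $t^{-1}\tilde\lambda_v(t)\cdot d_v\lambda_v(t)$ is holomorphic in $t$ and purely imaginary for $|t|=1$. It therefore equals its value $\tilde\lambda_v(0)\cdot dv$ at $t=0$. Since this value is purely imaginary and $\tilde\lambda_v(0)\cdot v=1$, we have $\tilde\lambda_v(0)=v^*=x$, which gives \eqref{phiexp}. Taking $t=1$ we also get
\begin{equation}\label{contact}
\xi\cdot d\phi=-\phi\cdot d\xi=-h\,x\cdot dx^*=\I h\alpha\quad\text{on }X.
\end{equation}
Put $\phi'(x)=\partial_w\phi(wx)|_{w=1}$. By \eqref{contact}, $\xi\cdot\phi'=h\ne0$. The number $\partial r\cdot\phi'$ is thus nonzero. It is real because $\I\phi'$ is tangent to $\Gamma$, and it is positive because $\phi(wx)\notin\Omega$. Hence $\phi'$ points out of $\Omega$, and $-\I\,\partial r\cdot d\phi=(\partial r\cdot\phi')\alpha$ is a positive multiple of $\alpha$. So $X$ and $\Gamma$ give two strongly pseudoconvex CR structures with the same contact form, and this is what makes $\Phi$ in \eqref{Phi} well defined, symmetric and of norm $<1$.

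Let $\cH_k$ be the space of homogeneous polynomials of degree $k$, regarded as a subspace of $L^2(X,\nu)$. These spaces are mutually orthogonal. Let $\cP_n=\cH_0\oplus\dots\oplus\cH_n$, and let $\cH$ be the closure of $\bigcup_n\cP_n$. The orthogonal projections onto $\cH_k$, $\cP_n$ and $\cH$ are denoted by $\Pi_k$, $P_n$ and $\Pi$. An operator $Q$ on $\cH$ is \emph{triangular} if $Q\cP_n\subset\cP_n$ for all $n$. Its \emph{diagonal blocks} are the operators $\Pi_kQ\Pi_k$ on $\cH_k$.

We define the \emph{Faber polynomials} $F_k(z,y)$, $y\in X$, by the expansion around $w=\infty$,
\begin{equation}\label{Faber}
\frac1{(1-\xi(wy)\cdot z)^d}=\sum_{k=0}^\infty F_k(z,y)w^{-k}.
\end{equation}
Note that $F_k(z,e^{\I\theta}y)=e^{-\I k\theta}F_k(z,y)$. Since $\xi(wy)=y^*/w+O(w^{-2})$, the function $F_k(\cdot,y)$ is a polynomial of degree $k$ with leading part $\binom{k+m}{k}(y^*\cdot z)^k$. For $f\in\cH_k$ set
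\begin{equation*}
Af(z)=\int_XF_k(z,y)f(y)\,d\nu(y).
\end{equation*}
The Cauchy--Leray formula for $\Omega_0$ states that $f(z)=\int_Xf(y)(1-y^*\cdot z)^{-d}\,d\nu(y)$ for $z\in\Omega_0$. Comparing terms of degree $k$ we find that
\begin{equation}\label{monic}
Af=f+\text{terms of lower degree}.
\end{equation}
We restrict $Af$ to $\Gamma$ and regard it as a function on $X$. By \eqref{phiexp}, if $p$ is a polynomial of degree $k$, then $p\circ\phi$ has no modes above $k$, and its $k$th mode is the leading part of $p$. Hence $\Pi A$ is triangular, with the identity in the diagonal blocks. By \eqref{monic}, replacing each $z^{\ma}$ by $Az^{\ma}$ does not change the determinant \eqref{Dn}. This gives the exact formula
\begin{equation}\label{exact}
D_n[e^g]=D_n^0\,\det(P_nTP_n)_{\cP_n},\qquad T=A^*WA.
\end{equation}

Next we recall what we need about Toeplitz operators. Let $\Lambda=\sum_k(k+1)\Pi_k$ and $T_f=\Pi f\Pi$ for $f\in C^\infty(X)$. We write $R\in\cO^{-s}$ if, for every $p$,
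\begin{equation*}
\|\Pi_lR\Pi_k\|\le C_p(1+k)^{-s}(1+|l-k|)^{-p}.
\end{equation*}
The class $\cO^0$ consists of the bounded operators whose iterated commutators with $\Lambda$ are all bounded. It is therefore closed under taking bounded inverses. Also, $\cO^{-s}\cO^{-s'}\subset\cO^{-s-s'}$. We write $Q\in\cT^{-s}$ if there are $f_s,f_{s+1},\ldots\in C^\infty(X)$ such that
\begin{equation*}
Q-\sum_{i=s}^{J-1}T_{f_i}\Lambda^{-i}\in\cO^{-J}\quad\text{for every }J>s,
\end{equation*}
and we call $f_s$ the \emph{symbol} of $Q$. The following facts are standard. The first two are the symbol calculus of \cite{BG}, and the third is the expansion in \cite{Ca}, \cite{Ze}, see also \cite{MM}.
\begin{enumerate}
\item[(T1)] We have $\cT^{-s}\cT^{-s'}\subset\cT^{-s-s'}$, and symbols multiply. Taking the adjoint conjugates the symbol.
\item[(T2)] If $Q,Q'\in\cT^0$ have symbols $f,f'$, then $[Q,Q']\in\cT^{-1}$ has the symbol
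\begin{equation*}
\{f,f'\}=\sum_a\big(\bar Z_af\,Z_af'-Z_af\,\bar Z_af'\big).
\end{equation*}
This bracket depends only on $\alpha$, so we may use a unitary frame for either $X$ or $\Gamma$.
\item[(T3)] If $\nu'$ is a smooth, positive, invariant measure on $X$, and $\Pi_k'$ is the reproducing kernel of $\cH_k$ in $L^2(\nu')$, then $\Pi_k'(x,x)\,d\nu'/d\nu$ has a complete expansion in decreasing powers of $k$ that begins with $k^m/m!$. This holds for every strongly pseudoconvex circled domain, uniformly in smooth compact families. In particular, for $Q\in\cT^{-s}$ with symbol $f$, the trace $\tr\Pi_kQ$ has such an expansion beginning with $(k^{m-s}/m!)\int f\,d\nu$.
\end{enumerate}

Let $C^\infty_-$ be the algebra of smooth functions on $X$ without positive modes. If $f\in C_-^\infty$, then $T_f$ is triangular. The following lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
The map $A$ extends to a bounded operator from $\cH$ to $L^2(X,\nu)$. There is a function $\gamma\in C^\infty_-$ with $\hat\gamma_0=0$ such that $\Pi A\in\cT^0$ has the symbol $e^\gamma$, and such that $A^*fA\in\cT^0$ has the symbol
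\begin{equation*}
f\,|e^\gamma|^2\det(I-\Phi^*\Phi)^{-1/2}
\end{equation*}
for every $f\in C^\infty(X)$.
\end{lemma}

We also need a criterion for invertibility.

\begin{lemma}\label{lem:inv}
Let $Q\in\cT^0$ be triangular with invertible diagonal blocks. Assume that its symbol is $e^\beta$, where $\beta\in C_-^\infty$ and $\hat\beta_0$ is real. Then $Q$ is invertible on $\cH$.
\end{lemma}

\begin{proof}
The operator $Q'=T_{e^{-\beta}}$ is triangular, and its diagonal blocks $\Pi_ke^{-\hat\beta_0}\Pi_k$ are positive definite. Both $Q'Q$ and $QQ'$ are therefore triangular with invertible diagonal blocks. By (T1), each has the form $I+R$ with $R\in\cT^{-1}$, so $R$ is compact. Suppose that $(I+R)f=0$. Since $R$ is triangular, $f'=(I-P_n)f$ satisfies $f'=-(I-P_n)Rf'$. For large $n$ this forces $f'=0$. Then $f\in\cP_n$, and so $f=0$. By the Fredholm alternative $Q'Q$ and $QQ'$ are invertible, and hence so is $Q$.
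\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:key} and \ref{lem:inv}, $\Pi A$ is invertible. Thus $A$ is bounded below, and $T\ge cI$ for some $c>0$. The symbol $\sigma$ of $T$ is positive, and since $\hat\gamma_0=0$,
\begin{equation}\label{logsigma}
\int_X\log\sigma\,d\nu=\int_X\Big(\log W-\frac12\log\det(I-\Phi^*\Phi)\Big)d\nu.
\end{equation}

For real $f\in C^\infty(X)$ put $f^-=\frac12\hat f_0+\sum_{j<0}\hat f_j$. Then $f^-\in C_-^\infty$ and $f=f^-+\overline{f^-}$. Let $\beta=(\log\sigma)^-$ and $Q_0=T_{e^{-\beta}}$. This operator is invertible by Lemma \ref{lem:inv}, and $Q_0^*TQ_0-I\in\cT^{-1}$ by (T1). Suppose that we have found $Q_0,\dots,Q_{s-1}$ such that
\begin{equation*}
(Q_0\cdots Q_{s-1})^*T(Q_0\cdots Q_{s-1})-I\in\cT^{-s}.
\end{equation*}
This operator is self-adjoint, so its symbol $f$ is real. Put $Q_s=I-T_{f^-}(\Lambda+L)^{-s}$, with the constant $L$ so large that $\|I-Q_s\|<1/2$. Then $Q_s$ is triangular and invertible, and by (T1) the same relation holds with $s+1$ in place of $s$. For any given $M>d$ we obtain an invertible triangular operator $Q=Q_0\cdots Q_{M-1}\in\cT^0$, with symbol $e^{-\beta}$, such that
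\begin{equation}\label{factor}
Q^*TQ=I+R,\qquad R\in\cT^{-M},\qquad I+R\ge cI.
\end{equation}
Since $QP_n=P_nQP_n$, and the diagonal blocks of each $Q_s$ are positive definite,
\begin{equation}\label{logdet}
\log\det(P_nTP_n)=\log\det(I+P_nRP_n)-2\sum_{k=0}^n\sum_{s=0}^{M-1}\log\det(\Pi_kQ_s\Pi_k)_{\cH_k}.
\end{equation}

We have $\dim\cH_k=\binom{k+m}{m}$. Summing the trace norms of the blocks, we see that $R$ is of trace class and that $R-P_nRP_n$ has trace norm $O(n^{d-M})$. The first term on the right in \eqref{logdet} is therefore $\log\det(I+R)+O(n^{d-M})$, where $\det(I+R)>0$.

Let $\Pi_k^t$ be the reproducing kernel of $\cH_k$ for the measure $e^{-t\hat\beta_0}\nu$. Differentiation in $t$ gives
\begin{equation*}
-2\log\det(\Pi_kQ_0\Pi_k)=2\int_0^1\!\int_X\hat\beta_0(x)\,\Pi_k^t(x,x)\,e^{-t\hat\beta_0(x)}\,d\nu\,dt.
\end{equation*}
By (T3) this has a complete expansion beginning with $(k^m/m!)\int\log\sigma\,d\nu$. For $s\ge1$ we have $\Pi_kQ_s\Pi_k=I-\frac12(k+1+L)^{-s}\Pi_k\hat f_0\Pi_k$. We expand the logarithm in a power series and apply (T1) and (T3) to each power. This gives a complete expansion that begins at order $k^{m-s}$.

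The Euler--Maclaurin formula now turns the sum over $k$ in \eqref{logdet} into an expansion in $\log n$ and $n^d,n^{d-1},\dots$, with leading term $(n^d/d!)\int\log\sigma\,d\nu$. Together with \eqref{exact} and \eqref{logsigma} this proves \eqref{mainexp} with the error $O(n^{d-M})$. Here $M$ is arbitrary, and the coefficients do not depend on $M$ because an asymptotic expansion is unique.
\end{proof}

For fixed $M$ the construction has finitely many steps, and the symbols involved depend continuously on $g$. The estimates for $Q$ and $R$ are therefore uniform for $g$ in a compact subset of $C^\infty(\Gamma)$.

It remains to justify the two statements made after Theorem \ref{thm:main}. The determinant $D_n^0$ is the product over $k\le n$ of the Gram determinants of the monomials in $\cH_k$. Along the family $\rho^t|z|^{1-t}$ of strongly pseudoconvex domains, the logarithmic derivative of the $k$th factor is
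\begin{equation*}
\int\Big(-2k\log\frac{\rho(z)}{|z|}+\partial_t\log\frac{d\nu_t}{d\nu_0}\Big)\Pi_k^t\,d\nu_t,
\end{equation*}
where $\Pi^t_k$ now denotes the diagonal of the reproducing kernel for the $t$th domain. We apply (T3), integrate in $t$ and sum over $k$. This gives \eqref{D0}, in which the first term comes from the unit sphere, $t=0$.

If $\mathcal E(\Gamma)=0$, then $\Phi=0$, and the components of $\phi$ are CR functions on $X$. By Bochner's extension theorem they belong to $\cH$. It follows from \eqref{phiexp} that $\phi(x)-x$ is constant. Conversely, $\Phi=0$ if $\phi$ is a translation.

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

We first show that $F_k$ is a Gaussian wave packet. Laplace's method then gives an expansion of the kernel of $A^*fA$ on the diagonal, and analyticity shows that the diagonal controls the operator.

Put $\delta(x,y)=\min_\theta|x-e^{\I\theta}y|$ and $\Delta=\{(x,y)\in X\times X\,;\,\delta(x,y)=0\}$. Given $x\in X$, choose a holomorphic map $u\mapsto\mathsf s(u)\in\C^d$, defined near $0\in\C^m$, with $\mathsf s(0)=x$ and $2\log\rho(\mathsf s(u))=|u|^2+O(|u|^3)$. Let $(u,\theta)$ denote the point $e^{\I\theta}\mathsf s(u)/\rho(\mathsf s(u))$. These coordinates cover a neighbourhood of the circle through $x$, and locally they can be chosen to depend smoothly on $x$. With $du$ denoting Lebesgue measure in the second formula,
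\begin{equation}\label{coord}
\alpha=d\theta+\im(\bar u\cdot du)+O(|u|^2),\qquad d\nu=\frac{m!}{\pi^m}\,(1+O(|u|))\,du\,\frac{d\theta}{2\pi}.
\end{equation}

We call a sequence $G_k\in C^\infty(X\times X)$ a \emph{Gaussian family} if $G_k=O(k^{-\infty})$ away from $\Delta$, and if near each point of $\Delta$
\begin{equation*}
G_k(x,y)=\frac{k^m}{m!}\,e^{k\psi(x,y)}\chi(x,y;k)+O(k^{-\infty}),\qquad \chi\sim\sum_{s\ge0}\chi_sk^{-s},
\end{equation*}
where $\psi$ is smooth and
\begin{equation}\label{phase}
\psi(e^{\I\theta}y,y)=\I\theta,\qquad d_x\psi=\I\alpha\ \text{ on }\Delta,\qquad \re\psi\le-c\,\delta^2.
\end{equation}
The errors and the expansion are understood in $C^\infty$, and $\psi$ is taken modulo $2\pi\I$. The first two conditions imply that $d_y\psi=-\I\alpha$ on $\Delta$, so the adjoint of a Gaussian family is a Gaussian family. By \eqref{coord}, \eqref{phase} and Taylor's formula,
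\begin{equation}\label{Taylor}
\psi\big((u,\theta),(v,\theta')\big)=\I(\theta-\theta')+\I\im(u\cdot\bar v)-q(u-v)+O(|u|^3+|v|^3).
\end{equation}
Here $q$ is a complex-valued quadratic form on $\mathbb R^{2m}$ with positive definite real part, which depends on $x$, $\theta$ and $\theta'$. Taking $v=0$ we see that all $\theta$-derivatives of $\psi-\I(\theta-\theta')$ are $O(\delta^2)$. Consequently, if $\partial_\theta$ generates the rotation of the first variable,
\begin{equation}\label{Gbound}
|(-\I\partial_\theta-k)^pG_k(x,y)|\le C_pk^me^{-ck\delta(x,y)^2}+O(k^{-\infty}),\qquad p\ge0.
\end{equation}
The off-diagonal expansion of the Bergman kernel, \cite{SZ}, \cite{BBS}, says that $\Pi_k(x,y)$ is a Gaussian family with $\chi_0=1$ on $\Delta$ and $q(u)=|u|^2/2$.

\begin{lemma}\label{lem:Faber}
The kernels $F_k(\phi(x),y)$ form a Gaussian family with $\chi_0=h(x)^{-d}$ on $\Delta$.
\end{lemma}

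\begin{proof}
Let $H(z,y,t)=1-\xi(e^{\I t}y)\cdot z$. If $z\in\Omega$, the left side of \eqref{Faber} has no pole in $|w|\ge1$, and so
\begin{equation*}
F_k(z,y)=\frac1{2\pi}\int_{-\pi}^\pi H^{-d}e^{\I kt}\,dt.
\end{equation*}
By \eqref{Cconv},
\begin{equation}\label{Hlow}
|H|\ge c\,|z-\phi(e^{\I t}y)|^2,\qquad z\in\overline\Omega.
\end{equation}
Integration by parts gives the required bound away from $\Delta$.

At a zero of $H$ with $z\in\overline\Omega$ we have $z=\phi(x)$ and $x=e^{\I t}y$, and $\partial_tH=\I h(x)\ne0$ by \eqref{contact}. By Malgrange's preparation and division theorems \cite[Sec.~7.5]{Ho}, near such a zero
\begin{equation*}
H=V(1-Ee^{-\I t}),\qquad V^{-d}=\sum_{s=0}^mV_s(1-Ee^{-\I t})^s+\tilde V(1-Ee^{-\I t})^d.
\end{equation*}
All the functions here are smooth, $V\ne0$, and $E$ and $V_s$ depend only on $(z,y)$. Evaluating and differentiating the first identity at a zero, we get
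\begin{equation}\label{dE}
E=e^{\I t},\qquad V=h(x),\qquad d_z\log E=\frac{\xi(x)\cdot dz}{h(x)}.
\end{equation}
If we take $t=\arg E$ in \eqref{Hlow}, we find that $|E|\neq1$ for $z\in\Omega$, and that $|1-|E||\ge c\,\delta(x,y)^2$ for $z=\phi(x)$. By \eqref{dE}, $|E|$ increases in the outward direction $\phi'$. Hence $|E|<1$ for $z\in\Omega$. Together with \eqref{contact} and \eqref{dE} this shows that $\psi(x,y)=\log E(\phi(x),y)$ satisfies \eqref{phase}.

The function $H^{-d}-\sum_sV_s(1-Ee^{-\I t})^{s-d}$ is smooth for all $t$, up to the boundary of $\Omega$. Taking Fourier coefficients we obtain
\begin{equation*}
F_k(z,y)=E^k\sum_{s=0}^mV_s\binom{k+m-s}{k}+O(k^{-\infty}),
\end{equation*}
first for $z\in\Omega$ and then, by continuity, for $z\in\Gamma$. On $\Delta$ we have $V_0=h(x)^{-d}$.
\end{proof}

From now on $F_k$ also denotes the integral operator with kernel $F_k(\phi(x),y)$, and we put $A_k=A\Pi_k=F_k\Pi_k$. By \eqref{Gbound} and Schur's test, $\|(-\I\partial_\theta-k)^pA_k\|\le C_p$. The part of $A_k$ that maps into functions of mode $l$ therefore has norm $O((1+|l-k|)^{-p})$ for every $p$. It follows that $A$ is bounded, and that $\Pi A$ and $A^*fA$ belong to $\cO^0$.

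\begin{lemma}\label{lem:chain}
Let $G^1,\dots,G^p$ be Gaussian families and $f\in C^\infty(X^{p-1})$. Let $j=(j_1,\dots,j_p)$ be integers with $|j_i|\le k/2$, and put $x_0=e^{\I\theta_0}x$, $x_p=x$. For every $J$ there is a constant $C_J$ such that
\begin{align*}
&e^{-\I k\theta_0}\int_{X^{p-1}}f(x_1,\dots,x_{p-1})\prod_{i=1}^pG^i_{k+j_i}(x_{i-1},x_i)\,d\nu(x_1)\cdots d\nu(x_{p-1})\\
&\qquad=\frac{k^m}{m!}\Big(\sum_{s<J}k^{-s}I_s(x,\theta_0;j)+O\big(k^{-J}(1+|j|)^{C_J}\|f\|_{C^{C_J}}\big)\Big).
\end{align*}
With $\theta_p=0$, the coefficients have the form
\begin{equation*}
I_s=\int e^{\I\sum_ij_i(\theta_{i-1}-\theta_i)}\,\mathsf p_s(x,\theta_0,\dots,\theta_{p-1};j)\,d\theta_1\cdots d\theta_{p-1},
\end{equation*}
where $\mathsf p_s$ is a polynomial in $j$ whose coefficients are smooth and depend linearly and continuously on $f$.
\end{lemma}

\begin{proof}
By \eqref{Gbound} only a small neighbourhood of the circle through $x$ contributes. Write $x_i=(u_i,\theta_i)$ there, and integrate first in $u=(u_1,\dots,u_{p-1})$ with the angles fixed. Let $k'=k+\min_ij_i$ and $\Psi=\sum_i\psi_i(x_{i-1},x_i)$, where $\psi_i$ is the phase of $G^i$. The integrand is $e^{k'\Psi}$ times an amplitude that contains the factor $\exp\sum_i(k+j_i-k')\psi_i$. This factor has modulus at most $1$, and its derivatives grow polynomially in $j$.

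By \eqref{Taylor}, $\Psi-\I\theta_0$ vanishes to second order at $u=0$. Also, $\re\Psi\le-c|u|^2$, so the critical point is nondegenerate. The method of stationary phase \cite[Thm.~7.7.5]{Ho}, in $2m(p-1)$ real variables, gives an expansion in integer powers of $1/k'$. Its coefficients are derivatives of the amplitude at $u=0$. Expanding in powers of $1/k$ instead, and integrating over the angles, we obtain the lemma.
\end{proof}

The next lemma allows us to pass from the diagonal to the operator norm.

\begin{lemma}\label{lem:diag}
For every $c>0$ there is an $\eta>0$ with the following property. Let $|l-k|\le k/2$, and let $R:\cH_k\to\cH_l$ have a kernel that satisfies
\begin{equation*}
|R(x,y)|\le C_0k^m\big(e^{-ck\delta(x,y)^2}+k^{-J}\big),\qquad |R(x,x)|\le C_0k^{m-J}
\end{equation*}
for $x,y\in X$. Then $\|R\|\le C_1k^{m-\eta J}$, where $C_1$ does not depend on $k$, $l$ or $R$.
\end{lemma}

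\begin{proof}
The kernel is a homogeneous polynomial of degree $l$ in $x$ and of degree $k$ in $\bar y$. Take $x,y\in X$ with $\delta=\delta(x,y)$ small, and rotate $y$ so that $|x-y|=\delta$. Put $z=(x+y)/2$ and $v=(x-y)/(2\I)$. The function $f(\tau)=R(z+\tau v,z+\bar\tau v)$ is holomorphic, and $f(\I)=R(x,y)$. Let
\begin{equation*}
\ell(\tau)=l\log\rho(z+\tau v)+k\log\rho(z+\bar\tau v).
\end{equation*}
By homogeneity, $|f|\le2C_0k^me^{\ell}$ everywhere, and $|f|\le C_0k^{m-J}e^{\ell}$ on the real axis. For $|\tau|\le2$ the function $\ell$ differs from a real affine, hence harmonic, function by $O(k\delta^2)$. Also, $\ell(\I)=0$. The two-constants theorem in the half disc $|\tau|<2$, $\im\tau>0$, gives
\begin{equation*}
|R(x,y)|\le2C_0k^{m-\vartheta J}e^{Ck\delta^2},
\end{equation*}
where $\vartheta\in(0,1)$ is absolute and $C$ depends only on $X$. We use this bound when $Ck\delta^2\le\frac12\vartheta J\log k$, in which case $\delta$ is small for large $k$. Otherwise we use the first hypothesis. This gives $\sup|R(x,y)|\le C_1k^{m-\eta J}$, and the supremum bounds the operator norm.
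\end{proof}

We can now show that $Q=A^*fA$ belongs to $\cT^0$. The same argument applies to $Q=\Pi A$. For $|j|\le k/2$, the block
\begin{equation*}
\Pi_{k+j}Q\Pi_k=\Pi_{k+j}F_{k+j}^*\,f\,F_k\Pi_k
\end{equation*}
is a product of Gaussian families. By \eqref{Gbound} its kernel is $O(k^me^{-ck\delta^2})+O(k^{-\infty})$. By Lemma \ref{lem:chain},
\begin{equation}\label{diagexp}
(\Pi_{k+j}Q\Pi_k)(x,x)=\frac{k^m}{m!}\Big(\sum_{s<J}k^{-s}e_{s,j}(x)+O\big(k^{-J}(1+|j|)^{C_J}\big)\Big).
\end{equation}
The function $e_{s,j}$ is of mode $j$. It decreases rapidly in $C^\infty$ as $|j|\to\infty$, since it is a $j$th Fourier coefficient of a polynomial in $j$ with smooth coefficients.

The blocks of $T_{f'}$, $f'\in C^\infty(X)$, satisfy the same Gaussian bound, with a constant $c$ that does not depend on $f'$. They also satisfy \eqref{diagexp}, with leading coefficient $\hat f'_j$. We can therefore choose $f_0=\sum_je_{0,j}$, and then successively $f_1,f_2,\ldots\in C^\infty(X)$, in such a way that $R_J=Q-\sum_{s<J}T_{f_s}\Lambda^{-s}$ satisfies
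\begin{equation*}
(\Pi_{k+j}R_J\Pi_k)(x,x)=O\big(k^{m-J}(1+|j|)^{C_J}\big).
\end{equation*}
We may assume that $C_J\ge2$. If $|j|\le k^{1/C_J}$, Lemma \ref{lem:diag} gives $\|\Pi_{k+j}R_J\Pi_k\|=O(k^{m-\eta(J-1)})$. For the remaining $j$ the same bound follows from $R_J\in\cO^0$. Taking the geometric mean with the estimate that defines $\cO^0$, we see that $R_J\in\cO^{-J'}$, where $J'\to\infty$ as $J\to\infty$. Since $R_J-R_{J_1}\in\cO^{-J}$ for all $J_1>J$, it follows that $R_J\in\cO^{-J}$. Thus $Q\in\cT^0$, with symbol $\sum_je_{0,j}$.

It remains to compute the symbols. Fix $x\in X$ and use the coordinates centered at $x$. By \eqref{coord}, \eqref{Taylor}, Lemma \ref{lem:Faber} and dominated convergence, the limit
\begin{equation*}
\cG_\theta(u,v)=\lim_{k\to\infty}\frac{m!}{k^m}\,e^{-\I k\theta}A_k\big((u/\sqrt k,\theta),(v/\sqrt k,0)\big)
\end{equation*}
exists and equals
\begin{equation*}
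h^{-d}\int_{\C^m}e^{\I\im(u\cdot\bar s)-q(u-s)}\,e^{s\cdot\bar v-|s|^2/2-|v|^2/2}\,\frac{ds}{\pi^m}.
\end{equation*}
Here $q$ is the quadratic form for $F_k$, and $h$ and $q$ are evaluated at $e^{\I\theta}x$. After the substitution $s=u-t$ the exponent becomes
\begin{equation*}
u\cdot\bar v-\tfrac12|u|^2-\tfrac12|v|^2+(\bar u-\bar v)\cdot t-q(t)-\tfrac12|t|^2.
\end{equation*}
Computing the Gaussian integral we get
\begin{equation}\label{limit}
\cG_\theta(u,v)=\omega\,\exp\Big(u\cdot\bar v-\tfrac12|u|^2-\tfrac12|v|^2+\tfrac12(\bar u-\bar v)\cdot\Xi(\bar u-\bar v)\Big),
\end{equation}
where $\Xi$ is a symmetric matrix and $\omega$ is the value at $e^{\I\theta}x$ of the function
\begin{equation}\label{omega}
\omega=h^{-d}\int_{\C^m}e^{-q(t)-|t|^2/2}\,\frac{dt}{\pi^m}\neq0.
\end{equation}

To identify $\Xi$, let $Z_a$ be the lift of $\partial/\partial u_a$ to $\ker\alpha$. This frame is unitary for $X$ along $u=0$. The convergence above persists after applying $k^{-1/2}Z_a$ or $k^{-1/2}\bar Z_a$ in the first variable. By \eqref{coord} these operators act in the limit as $\partial/\partial u_a-\bar u_a/2$ and $\partial/\partial\bar u_a+u_a/2$. They multiply $\cG_\theta(u,0)$ by $-\bar u_a$ and $(\Xi\bar u)_a$, respectively. Since $A_k(\cdot,x)$ is the restriction of a polynomial to $\Gamma$, it is annihilated by the vectors \eqref{Phi}. Hence $\Xi=\Phi(e^{\I\theta}x)$.

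Next we show that $\omega=e^\gamma$ with $\gamma$ as in the lemma. The function $\omega$ is smooth on $X$, being the leading coefficient of $A_k(x,x)$. By \eqref{monic}, $e^{-\I k\theta}A_k(e^{\I\theta}x,x)$ has no positive Fourier modes in $\theta$, and its mean is $\Pi_k(x,x)$. Letting $k\to\infty$ we find that $\omega\in C_-^\infty$ and $\hat\omega_0=1$. The integral in \eqref{omega} has a continuous logarithm, because the quadratic forms with positive definite real part form a convex set. The function $h$ has no zeros in the exterior discs. So $\omega$ has winding number zero on each circle, and its holomorphic extension to the exterior disc has no zeros. Thus $\omega=e^\gamma$ with $\gamma\in C_-^\infty$ and $\hat\gamma_0=0$.

In the same way $\cG_\theta(u,0)$ has no positive modes in $\theta$, for each $u$. Hence the same is true of $\omega\Phi$ and of $\Phi$. This is the holomorphic extension used in Theorem \ref{thm:kernel}, and it has norm $<1$ by the maximum principle.

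We use the following Gaussian integral, valid for symmetric matrices $\Phi_1,\Phi_2$ of norm $<1$:
\begin{equation}\label{gauss}
\int_{\C^m}\exp\Big(-|u|^2+\tfrac12\bar u\cdot\Phi_1\bar u+\tfrac12u\cdot\bar\Phi_2u\Big)\frac{du}{\pi^m}=\det(I-\Phi_1\Phi_2^*)^{-1/2}.
\end{equation}
For $Q=A^*fA$, the leading coefficient in \eqref{diagexp} is
\begin{equation*}
e_{0,j}(x)=\int_{-\pi}^\pi e^{-\I j\theta}f(e^{\I\theta}x)\int_{\C^m}|\cG_\theta(u,0)|^2\,\frac{du}{\pi^m}\,\frac{d\theta}{2\pi}.
\end{equation*}
By \eqref{limit} and \eqref{gauss} this is the $j$th mode of $f|\omega|^2\det(I-\Phi^*\Phi)^{-1/2}$. For $Q=\Pi A$ there is no factor $f$, and the inner integral is replaced by $\pi^{-m}\int e^{-|u|^2/2}\cG_\theta(u,0)\,du=\omega(e^{\I\theta}x)$. This completes the proof of Lemma \ref{lem:key}.

\section{Proof of Theorem \ref{thm:strong}}\label{sec:strong}

Consider the weight $e^{tg}$, $|t|\le1$. In this section $W$, $Q$ and $R$ refer to this weight, with $M=d+1$ in \eqref{factor}, and all estimates are uniform in $t$. Put
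\begin{equation*}
U=AQ,\qquad \tau(f)=U^*WfU.
\end{equation*}
Then $U$ maps $\cP_n$ onto the polynomials of degree at most $n$, and $U^*WU=I+R$. By Lemma \ref{lem:key} and (T1), $\tau(f)\in\cT^0$ has the symbol $f$.

In the basis given by $U$, the moment matrix for the weight $e^{(t+s)g}$ is $P_n\tau(e^{sg})P_n$. Let $G_n$ be the inverse of $I+P_nRP_n$ on $\cP_n$, extended by zero. Differentiating twice at $s=0$ we find
\begin{equation*}
\frac{d^2}{dt^2}\log D_n[e^{tg}]=\tr G_n\tau(g^2)-\tr G_n\tau(g)G_n\tau(g).
\end{equation*}
By \eqref{factor}, $G_n-P_n$ is bounded in trace norm. Therefore
\begin{equation}\label{var}
\frac{d^2}{dt^2}\log D_n[e^{tg}]=\|(I-P_n)\tau(g)P_n\|_{HS}^2+\tr P_n\big(\tau(g^2)-\tau(g)^2\big)+O(1).
\end{equation}

Since $\tau(g)-T_g\in\cO^{-1}$ and $\Pi_{k+j}g\Pi_k=\Pi_{k+j}\hat g_j\Pi_k$, Lemma \ref{lem:chain} gives
\begin{equation*}
\|\Pi_{k+j}\tau(g)\Pi_k\|_{HS}^2=\frac{k^m}{m!}\int_X|\hat g_j|^2\,d\nu+O\big(k^{m-1}j^{-p}\big),\qquad j,k\ge1,
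\end{equation*}
for every $p$. For given $j\le n$ there are $j$ values of $k$ with $k\le n<k+j$. Hence the first term on the right in \eqref{var} equals
\begin{equation}\label{var1}
\frac{n^m}{m!}\sum_{j=1}^\infty j\int_X|\hat g_j|^2\,d\nu+O(n^{m-1}).
\end{equation}

For the second term, let $\mathsf B(f,f')$ be the symbol of $\tau(ff')-\tau(f)\tau(f')\in\cT^{-1}$. By (T3),
\begin{equation}\label{var2}
\tr P_n\big(\tau(ff')-\tau(f)\tau(f')\big)=\frac{n^m}{m\cdot m!}\int_X\mathsf B(f,f')\,d\nu+O(n^{m-1}\log n).
\end{equation}
We compute $\mathsf B$ algebraically. The operator $U$ is bounded below, so its range is the closure of the polynomials in $L^2(W\,d\nu)$. The orthogonal projection onto this range is $U(I+R)^{-1}U^*W$. Multiplication by a holomorphic polynomial $p$ preserves the range, and so
\begin{equation*}
\tau(fp)=\tau(f)(I+R)^{-1}\tau(p).
\end{equation*}
Now $(I+R)^{-1}-I=-R(I+R)^{-1}\in\cO^{-2}$. Using also the adjoint relation, we obtain $\tau(\bar qfp)=\tau(\bar q)\tau(f)\tau(p)$ modulo $\cO^{-2}$, for holomorphic polynomials $p$ and $q$. If $f=\bar qp$ and $f'=\bar q'p'$, it follows that
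\begin{equation*}
\tau(ff')-\tau(f)\tau(f')=\tau(\bar q)\,[\tau(\bar q'),\tau(p)]\,\tau(p')\quad\text{modulo }\cO^{-2}.
\end{equation*}
We apply (T2) with a unitary frame for $\Gamma$. Then $\bar Z_ap=0$ and $Z_a\bar q=0$, and likewise for $p'$ and $q'$, so that
\begin{equation}\label{Bform}
\mathsf B(f,f')=\bar q\,p'\sum_a\bar Z_a\bar q'\,Z_ap=\sum_aZ_af\,\bar Z_af'.
\end{equation}

By \eqref{var2} and the Banach--Steinhaus theorem, $\int\mathsf B(f,f')\,d\nu$ is continuous in each argument on $C^\infty(\Gamma)$. The polynomials in $z$ and $\bar z$ are dense in this space. Hence \eqref{Bform} gives $\int\mathsf B(g,g)\,d\nu=\int|\bar\partial_bg|^2\,d\nu$. Inserting \eqref{var1} and \eqref{var2} into \eqref{var}, we conclude that
\begin{equation}\label{second}
\frac{d^2}{dt^2}\log D_n[e^{tg}]=\frac{n^m}{m!}\|g\|_\Gamma^2+O(n^{m-1}\log n),
\end{equation}
uniformly for $|t|\le1$.

By \eqref{gas}, $D_n[e^{tg}]/D_n[1]=\E_n[e^{tS_n(g)}]$, and the derivative of the logarithm at $t=0$ is $\E_n[S_n(g)]$. Integrating \eqref{second} twice from $0$ to $1$ gives \eqref{strong}. Integrating instead from $0$ to $sn^{-m/2}$ shows that the Laplace transform at $s$ of $n^{-m/2}(S_n(g)-\E_n[S_n(g)])$ tends to $\exp(s^2\|g\|_\Gamma^2/(2\,m!))$ for every real $s$. This proves the central limit theorem.

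\section{Proof of Theorem \ref{thm:kernel}}\label{sec:kernel}

We return to the weight $e^g$, and let $U=AQ$ with $Q$ as in \eqref{factor} and $M>2d$. For $z\in\C^d$ let $e_{k,z}\in\cH_k$ represent the functional $f\mapsto(Uf)(z)$ on $\cH_k$, and put $u_k(z)=\|e_{k,z}\|^2$. Let $R_n=P_nRP_n$ and $R_n'=(I+R_n)^{-1}-I$. Since the Gram matrix of $U$ on $\cP_n$ is $I+R_n$,
\begin{equation}\label{Ksum}
K_n(z)=\sum_{k=0}^nu_k(z)+\Big\langle R_n'\sum_{k=0}^ne_{k,z},\sum_{k=0}^ne_{k,z}\Big\rangle.
\end{equation}

We first find the asymptotics of the kernel of $U\Pi_kU^*$ at two points on the same circle. Write $Q=\sum_{s<J}T_{f_s}\Lambda^{-s}$ modulo $\cO^{-J}$. Evaluation of $A_l$ at a point of $\Gamma$ has norm $O(l^{m/2})$, so the remainder contributes $O(k^{m-J})$ to the kernel. The other terms are powers of $k+1$ times sums over $j$ and $j'$ of products of the form
\begin{equation*}
F_{k+j}\Pi_{k+j}\,\hat f_j\,\Pi_k\,\overline{\hat f'_{j'}}\,\Pi_{k+j'}F_{k+j'}^*.
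\end{equation*}
The modes of a smooth function decrease rapidly, so the terms with $|j|>k/2$ or $|j'|>k/2$ are negligible, and the expansions given by Lemma \ref{lem:chain} can be summed. Thus, for $x\in X$ and $|w|=|w'|=1$,
\begin{equation}\label{twopoint}
(w\bar w')^{-k}\,(U\Pi_kU^*)(wx,w'x)\sim\frac{k^m}{m!}\sum_{s\ge0}\mathcal M_s(x,w,w')\,k^{-s},
\end{equation}
uniformly, with smooth coefficients.

The scaling limit of $AT_f\Pi_k$, taken as in Section \ref{sec:key}, is $f(e^{\I\theta}x)\cG_\theta(u,v)$. The symbol of $Q$ is $e^{-\beta}$. Put $\cD=e^{\beta-\gamma}$. Integrating in the middle variable and using \eqref{limit} and \eqref{gauss}, we get
\begin{equation}\label{M0}
\mathcal M_0(x,w,w')=\frac{\det\big(I-\Phi(wx)\Phi(w'x)^*\big)^{-1/2}}{\cD(wx)\,\overline{\cD(w'x)}}.
\end{equation}
The function $\cD$ extends holomorphically and without zeros to the exterior discs. On $X$ we have $|\cD|^2=\sigma|e^{-\gamma}|^2$, which is \eqref{Szfun} by Lemma \ref{lem:key}. In particular $\mathcal M_0(x,1,1)=1/W(x)$. So, on $\Gamma$, the function $u_k$ has a complete expansion beginning with $k^m/(m!\,W)$.

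Next we treat the last term in \eqref{Ksum}. We have $R_n'=-R_n+R_n(I+R_n)^{-1}R_n$, and the inverses are uniformly bounded by \eqref{factor}. Let $R'=(I+R)^{-1}-I$. Since $R\in\cO^{-M}$,
\begin{equation}\label{Rprime}
\|\Lambda^dR_n'\Lambda^d\|\le C,\qquad \|\Lambda^d(R_n'-R')\Lambda^d\|=O(n^{2d-M}).
\end{equation}
For $z\in\Gamma$ the series $\sum_k\Lambda^{-d}e_{k,z}$ converges uniformly in $\cH$, because $u_k=O(k^m)$. Also, $R_n'=P_nR_n'P_n$. The last term in \eqref{Ksum} is therefore equal to a fixed continuous function of $z$, up to an error $O(n^{2d-M})$. Summing the expansion of $u_k$ by the Euler--Maclaurin formula, and taking $M$ large, we obtain \eqref{Kon}.

Finally, $U\cH_k$ consists of polynomials of degree at most $k$. By \eqref{phiexp}, the left side of \eqref{twopoint} is thus holomorphic in $w$ and antiholomorphic in $w'$ on the exterior discs, when the polynomials are evaluated at $\phi(wx)$ and $\phi(w'x)$. The same is true of \eqref{M0}. By the maximum principle,
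\begin{equation*}
u_k(\phi(wx))=\frac{k^m}{m!}\,|w|^{2k}\big(\mathcal M_0(x,w,w)+O(1/k)\big)
\end{equation*}
uniformly for $|w|\ge1$, and $\mathcal M_0(x,w,w)$ is bounded below. For $|w|\ge1+\epsilon$ we have
\begin{equation*}
\sum_{k=0}^nk^m|w|^{2k}=n^m\frac{|w|^{2n+2}}{|w|^2-1}\big(1+O(1/n)\big).
\end{equation*}
By \eqref{Rprime}, the last term in \eqref{Ksum} is at most $C\sum_{k\le n}(k+1)^{-2d}u_k$ in absolute value. This is smaller than the first term by a factor $O(n^{-2d})$. We have proved \eqref{Kout}.

\end{document}
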